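\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{mainthm}{Theorem}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bZp}{\bar{\mathbb{Z}}_p}
\newcommand{\bFp}{\bar{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tR}{\widetilde{\mathcal{R}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\widetilde{\mathbf{A}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Cf}{\mathbf{C}^\flat}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fM}{\mathfrak{M}}
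\newcommand{\fL}{\mathfrak{L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cond}{\operatorname{cond}}

\begin{document}

\title[Crystalline lifts modulo prime powers]{Crystalline lifts modulo prime powers:\\ uniform bounds for weights and ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Qp$ be finite and let $\rho:G_K\to\GL_n(\bZp)$ be de Rham. We show that the largest ramification break of $\rho$ modulo $p$ agrees with that of the inertial type of $\rho$ up to $\log_pn+O(1)$, whatever the Hodge--Tate weights and the coefficient field.

As an application, if $\rho$ is semistable, then $\rho$ modulo $p^m$ is a quotient of a crystalline lattice whose rank and weights are bounded in terms of $K$, $n$ and $m$ alone. Modulo a fixed positive power of $p$, it has an $n$-dimensional crystalline lift of bounded regular weights.
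\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a finite extension $K$ of $\Qp$. By a \emph{lattice} we mean a finite free $\cO_E$-module $T$ with a continuous linear action of $G_K$. Here $E/\Qp$ is a finite extension, which depends on $T$ and which we are free to enlarge. For rational $a>0$, we write $p^a$ for an element of valuation $a$.

Our problem is to decide when $T/p^a$ comes from a crystalline representation, and how large the Hodge--Tate weights have to be. It arises in (i) the construction of geometric lifts of mod $p^m$ representations \cite{NP26}, (ii) the weight part of Serre's conjecture modulo $p^m$ \cite{KRW16}, and (iii) the study of ramification bounds \cite{CL11}.

Over $\bFp$ much is known. Emerton and Gee \cite{EG23} construct crystalline lifts for $\GL_n$, and finitely many Hodge types suffice for all residual representations. Lin treats $G_2$ for $p>3$ \cite{L20}, and more recently $F_4$ \cite{L26}. These results do not pass to $\bZp/p^m$ by d\'evissage, because the length of $T/p^m$ grows with the ramification index of $E$. For instance, Gao and Liu \cite{GL20} write $T/p^m$ as a quotient of a crystalline lattice, but their weights depend on the rank of $T$ over $\Zp$.

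Modular forms suggest that $E$ should play no role. Using an argument of Calegari, Kiming, Rustom and Wiese \cite{KRW16} show for $p\ge5$ that the eigenforms of a given level prime to $p$ are, modulo $p^m$, weak eigenforms of bounded weight. They ask whether there is a purely local weight bound for two-dimensional crystalline representations of $G_{\Qp}$. We prove one for all $p$, all $K$ and all dimensions.

\begin{mainthm}[Theorem \ref{thm:main}]\label{thm:A}
Fix $K$ and $n$. Let $T$ run over all semistable lattices of rank $n$, with arbitrary Hodge--Tate weights and arbitrary coefficient field.
\begin{enumerate}
\item For each $m\ge1$ there are $N$ and $h$ such that every $T/p^m$ is a quotient of a crystalline lattice of rank at most $N$ with Hodge--Tate weights in $[0,h]$.
\item There are $\epsilon>0$ and a finite set of regular Hodge types such that every $T/p^\epsilon$ has a crystalline lift of rank $n$ with Hodge type in this set.
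\end{enumerate}
\end{mainthm}

Part (1) is the local counterpart of the weak weight bound of \cite{KRW16}. The counterpart of their strong weight bound would be $N=n$ for every $m$. We prove this only for the small exponent in (2). The constants $N$, $h$ and $\epsilon$ are not explicit.

\subsection{Overview of the method and comparison with earlier work}

The proof has four steps:
\begin{itemize}
\item[(Step 1)] bound the operator $\psi$ on the $(\varphi,\Gamma)$-module of $T$, for the norm defined by $T$ itself;
\item[(Step 2)] convert this bound into a ramification bound for $T/p$;
\item[(Step 3)] place all representations of bounded ramification in a finite type part of the Emerton--Gee stack, and lift them modulo $p^\epsilon$;
\item[(Step 4)] pass from $p^\epsilon$ to $p^m$ by Galois cohomology.
\end{itemize}

The main point is Step 1. For semistable $T$, the group $\Gamma$ acts almost trivially on a basis coming from $D_{\mathrm{st}}$, but the distance from that basis to $T$ grows with the weights. We never estimate this distance. Instead, we write $\varphi\psi$ as a limit of polynomials in a difference operator $U=z^{-1}(\gamma-1)$. The good basis shows that the iterates $U^kx$ satisfy an integral linear relation of order at most $pn$. Since $\gamma$ is an isometry for the norm defined by $T$, this relation bounds all the iterates. In this way the dimension takes the place of the weights.

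The recurrence argument adapts to difference operators the cyclic vector estimates of Dwork--Robba \cite{DR80} and Christol--Dwork \cite{CD94}. Step 2 uses Fontaine's criterion \cite{Fo85} and an argument of Sen \cite{Se72}. Step 3 takes the lifting theorem of \cite{EG23} as input. The use of unramified base change in Step 4 comes from \cite{GL20}.

\subsection{Ramification as the obstruction to crystalline lifting}

Put $G=G_{\Qp}$ and let $G^u$ be its upper ramification groups, in Serre's numbering. If the inertia group of $K$ acts on $M$, set
\[
b(M)=\inf\{u\ge0 : G^u\subset G_K\text{ and }G^u\text{ acts trivially on }M\}.
\]
For $L/\Qp$ finite, set $b(L)=\inf\{u\ge 0:G^u\subset G_L\}$. The \emph{conductor} of a de Rham lattice is $\cond(T)=b(D_{\mathrm{pst}}(T[1/p]))$. Equivalently, it is the infimum of $b(L)$ over the finite extensions $L/K$ over which $T$ is semistable. A semistable lattice has conductor $b(K)$.

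\begin{mainthm}[Theorem \ref{thm:conductor}]\label{thm:B}
For every de Rham lattice $T$ of rank $n$ and every integer $m\ge1$,
\[
\cond(T)-\log_pn-13\ \le\ b(T/p^m)\ \le\ \cond(T)+m+\log_pn+13 .
\]
\end{mainthm}

This is an analogue, for $\ell=p$, of the fact that reduction modulo $\ell$ preserves wild ramification. Through a faithful representation it applies to any reductive group; for $G_2$ one can take $n=7$.

The bounds of \cite{Fo85,Ha09,CL11,Cou24} all depend on the weights. For weights in $[0,h]$, the bound of \cite{CL11} has size $m+\log_p(mh)+O_K(1)$. There is also an elementary bound for arbitrary lattices (iterate Lemma \ref{lem:sen}), but it grows with $E$. Theorem \ref{thm:B} involves neither $h$ nor $E$. Other descriptions of the conductors of de Rham representations are given in \cite{Ma04,Co08b}.

\begin{exa}
For crystalline lattices the upper bound is sharp up to the additive constant. Let $K=\Qp$, $p>2$ and $n\ge2$. Let $G$ act on
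\[
T=\Zp[S]\Big/\prod_{i=0}^{n-1}\bigl(1+S-(1+p)^{i(p-1)p^m}\bigr)
\]
through its cyclotomic quotient $1+p\Zp$, with $1+p$ acting by $1+S$. Then $T[1/p]$ is a sum of powers of the cyclotomic character, and $T/p^m=(\mathbb Z/p^m)[S]/S^n$. Computing the order of $1+S$ gives $b(T/p^m)=m+\lfloor\log_p(n-1)\rfloor$.
\end{exa}

In the following sense, ramification is the only obstruction.

\begin{mainthm}[Theorem \ref{thm:main}]\label{thm:C}
For a set $\Sigma$ of lattices of rank $n$, the following are equivalent:
\begin{enumerate}
\item[(i)] $b(T/p)$ is bounded on $\Sigma$;
\item[(ii)] for some $\epsilon>0$, every $T/p^\epsilon$ has a crystalline lift of rank $n$;
\item[(iii)] for each $m$, the modules $T/p^m$ are quotients of crystalline lattices of bounded rank and bounded Hodge--Tate weights.
\end{enumerate}
If all $T\in\Sigma$ are de Rham, these hold if and only if $\cond(T)$ is bounded on $\Sigma$.
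\end{mainthm}

\subsection{Organization}

Section \ref{sec:rings} collects estimates on ramification groups and period rings. Step 1 is Section \ref{sec:psi}, and Theorem \ref{thm:B} is proved in Section \ref{sec:ram}. Section \ref{sec:machine} carries out Step 3. Theorems \ref{thm:A} and \ref{thm:C} are proved in Section \ref{sec:main}.

\section{Ramification groups and overconvergent rings}\label{sec:rings}

The material of this section is standard; see \cite{Be02,Co08a,KL15}. We give proofs where we need explicit constants.

\subsection{Ramification groups}

Let $\chi$ be the cyclotomic character, which has Hodge--Tate weight $-1$. Put $H_L=G_L\cap\ker\chi$ and $H=H_{\Qp}$. Let $\Cf$ be the tilt of $\mathbb C_p$, let $\varepsilon=(1,\zeta_p,\dots)$, and put $\bar X=\varepsilon-1$. We normalize the valuation $v$ of $\Cf$ by $v(\bar X)=1$. Let $\bE=\Fp(\!(\bar X)\!)$, so that $H=\Gal(\bE^{\mathrm{sep}}/\bE)$, and let $\bE_L$ be the fixed field of $H_L$.

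The Herbrand function of $\Qp(\mu_{p^\infty})/\Qp$ sends an integer $k\ge1$ to $p^k-1$. By \cite[\S3.3]{Wi83},
\[
\chi(G^k)=1+p^k\Zp,\qquad G^k\cap H=H^{p^k-1}.
\]

\begin{lem}\label{lem:norms}
Let $L/\Qp$ be finite, and let $k\ge c\ge1$ be integers with $G^c\subset G_L$.
\begin{enumerate}
\item The different of $\bE_L/\bE$ has valuation at most $p^c$.
\item Let $g\in G^k$. Then $v(gy-y)\ge p^k-p^c$ for $y\in\cO_{\bE_L}$, and $v(gy-y)\ge v(y)+p^k-p^c-1$ for $y\in\bE_L$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $L/\Qp$ is Galois. Let $e$, $\mathfrak d$ and $\Psi$ be the ramification index, the valuation of the different and the Herbrand function (from upper to lower numbering) of $\bE_L/\bE$. Since $H^{p^c-1}\subset H_L$,
\begin{equation}\label{eq:herbrand}
(\Psi(u)+1)/e=u+1-\mathfrak d\qquad(u\ge p^c-1).
\end{equation}
Taking $u=p^c-1$ gives (1). The field of norms respects ramification filtrations \cite[\S3.3]{Wi83}, so $g$ acts on $\bE_L$ with lower ramification number at least $\Psi(p^k-1)$. This gives the first inequality of (2). Applying it to a uniformizer gives the second.
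\end{proof}

\begin{lem}\label{lem:sen}
Let $T$ be a lattice and put $b_a=b(T/p^a)$. Then $b_{2a}\le b_a+2$ for $0<a\le1$, and $b_m\le b_1+m+1$ for integers $m\ge1$.
\end{lem}

\begin{proof}
Let $L$ be the Galois closure over $\Qp$ of the splitting field of $T/p^a$, so $b(L)=b_a$. Let $u>b_a+1$. By class field theory, the images of $G^u$ and $G^{u+1}$ in $G_L^{\mathrm{ab}}$ are unit groups $U_L^i$ and $U_L^{i+e_L}$ with $i>e_L$. The second consists of the $p$-th powers of the first.

If $a\le1$, then $G_L$ acts on $T/p^{2a}$ through an abelian group killed by $p$. So $b_{2a}\le b_a+2$, and in the same way $b_3\le b_2+2$. If $a\ge2$, then $G_L$ acts on $T/p^{a+2}$ through an abelian group, and the $p$-th power of a matrix which is $1$ modulo $p^{a+1}$ is $1$ modulo $p^{a+2}$. Hence $b_{a+2}\le\max(b_a+2,b_{a+1}+1)$. Now use induction.
\end{proof}

\subsection{Overconvergent rings}\label{ss:rings}

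For $r>0$, let $\tA^r$ be the ring of $y=\sum p^k[y_k]\in W(\Cf)$ with $v(y_k)+kr\to\infty$. It is complete for the valuation
\[
w_r(y)=\min_k\,(v(y_k)+kr).
\]
Put $\tA^\dagger=\bigcup_r\tA^r$. Let $\tR^s$ be the completion of $\tA^s[1/p]$ for the family $(w_r)_{r>s}$. These rings are domains which increase with $s$, and each $w_r$ extends to a $G$-invariant valuation on them. Frobenius is a bijection $\tR^s\to\tR^{ps}$, with $w_{pr}\circ\varphi=p\,w_r$.

For nonzero $y\in\tR^s$, the function $r\mapsto w_r(y)$ is concave. If also $y\in\tA^\dagger$, it is nondecreasing for large $r$, hence for all $r>s$. Writing $\bar y$ for the reduction modulo $p$, we get
\begin{equation}\label{eq:mono}
v(\bar y)\ge w_{r'}(y)\ge w_r(y)\qquad(y\in\tA^\dagger\cap\tR^s,\ r'\ge r>s).
\end{equation}

Until the end of Subsection \ref{ss:small}, fix a finite Galois extension $L/\Qp$ and an integer $c\ge1$ with $G^c\subset G_L$. Put $q=p^{c+2}$, and choose $\gamma\in G^{c+2}$ with $\chi(\gamma)=1+q$. Set
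\[
X=[\varepsilon]-1,\qquad z=(1+X)^q-1=\varphi^{c+2}(X),\qquad U=z^{-1}(\gamma-1).
\]
The element $z$ is a unit of $\tR^q$, and $w_r(z)=q$ for $r>q$.

Write $\bE_L=k'(\!(\bar Y)\!)$, and lift the Eisenstein polynomial of $\bar Y$ to a monic polynomial $P$ over $W(k')[\![X]\!]$. For $r>2p^c$ we have $w_r(P([\bar Y]))\ge r$, and by Lemma \ref{lem:norms}, $P'([\bar Y])$ is a unit of $\tA^r$ of valuation at most $p^c$. By Hensel's lemma, the root $Y$ of $P$ lifting $\bar Y$ satisfies
\begin{equation}\label{eq:Y}
w_r(Y-[\bar Y])\ge r-p^c\qquad(r>2p^c).
\end{equation}
The $p$-adic completion of $W(k')(\!(Y)\!)$ is Fontaine's ring $\bA_L$. Put $\bA_L^\dagger=\bA_L\cap\tA^\dagger$.

For $s\ge q$, let $\cR^s$ be the closure of $W(k')[1/p,Y^{\pm1}]$ in $\tR^s$. By \eqref{eq:Y}, $w_r$ restricts to the Gauss valuation on it. So $\cR=\bigcup\cR^s$ is the Robba ring of $L$. Let $\cF^s$ and $\cF$ be the fraction fields of $\cR^s$ and $\cR$.

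\begin{lem}\label{lem:rings}
Let $r>s\ge q$.
\begin{enumerate}
\item $\bA_L^\dagger\cap\tR^s\subset\cR^s$. In particular $\gamma(\cR^s)=\cR^s$ and $\varphi(\cR^s)\subset\cR^{ps}$.
\item $w_r(\gamma f-f)\ge w_r(f)+q-p^c-1$ for $f\in\cF^s$.
\item The elements $(1+X)^i$, $0\le i<p$, form a basis of $\cF^{ps}$ over $\varphi(\cF^s)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given $y$, let $f_0$ be the Laurent series in $Y$ with Teichm\"uller coefficients which lifts $\bar y$. By \eqref{eq:mono}, $w_r(f_0)\ge w_r(y)$. So $y_1=(y-f_0)/p$ has $w_r(y_1)\ge w_r(y)-r$. Repeating, we get $y=\sum_{i<k}p^if_i+p^ky_k$, with $w_{r'}(p^ky_k)\ge w_r(y)+k(r'-r)$ for $r'>r>s$. Thus $y=\sum p^if_i\in\cR^s$.

(2) By \eqref{eq:Y} and Lemma \ref{lem:norms}, $w_r(\gamma(Y)/Y-1)\ge q-p^c-1$. Moreover $\gamma$ fixes $W(k')$.

(3) By \eqref{eq:Y}, $w_{pr}(\varphi(Y)/Y^p-1)>0$. Successive approximation shows that $1,Y,\dots,Y^{p-1}$ is a basis of $\cR^{ps}$ over $\varphi(\cR^s)$. The families $(Y^i)$ and $((1+X)^i)$ are both bases of $\bA_L^\dagger$ over $\varphi(\bA_L^\dagger)$, so the matrix relating them has nonzero determinant.
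\end{proof}

\subsection{Coefficients}

Give $E$ the valuation $w_r=r\,v_p$. A subscript $E$ means $\otimes_{\Qp}E$, with the tensor product valuation. The ring $\cF_E^s$ is a finite product of fields, each stable under $\gamma$. On each factor $w_r$ is a Gauss valuation, hence is multiplicative, and Lemma \ref{lem:rings}(2) holds there. On the product, $w_r$ is the minimum over the factors.

Let $T$ be a lattice for $G_L$ and put $V=T[1/p]$. Declare an $\cO_E$-basis of $T$ to be orthonormal. This defines a $G_L$-invariant valuation $w_r$ on $V\otimes_{\Qp}\operatorname{Frac}\tR^s$ for $r>s$. The module $T$ has an orthogonal $\Zp$-basis whose elements have valuation in $[0,r)$. So \eqref{eq:mono} gives
\begin{equation}\label{eq:reduce}
v(\bar x)\ge w_r(x)-r\qquad\bigl(x\in(T\otimes\tA^\dagger)\cap(V\otimes\tR^s)\bigr).
\end{equation}
Here $v$ on $T/p\otimes_{\Fp}\Cf$ is the minimum of the valuations of the coordinates in an $\Fp$-basis of $T/p$.

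By \cite{CC98}, the $(\varphi,\Gamma)$-module of $T$ descends to a free $\cO_E\otimes\bA_L^\dagger$-module $D^\dagger(T)\subset T\otimes\tA^\dagger$, and $D^\dagger(T)\otimes\tA^\dagger=T\otimes\tA^\dagger$. Put $D^\dagger(V)=D^\dagger(T)[1/p]$. The operator $\psi$ is defined by $\psi(\sum_{i<p}(1+X)^i\varphi(x_i))=x_0$, and it preserves $D^\dagger(T)$.

\section{An analysis of the operator $\psi$}\label{sec:psi}

\subsection{Iterates of a difference operator}

\begin{lem}\label{lem:cyclic}
Let $(F,w)$ be a valued field with an automorphism $\gamma$ and an element $z$ of valuation $q>0$. Assume $w(\gamma f-f)\ge w(f)+q$ for all $f\in F$. Let $M$ be an $F$-vector space of dimension $d$ with a semilinear action of $\gamma$, and put $U=z^{-1}(\gamma-1)$. Let $x\in M$ be such that the vectors $U^kx$, $k\ge0$, span $M$ and have bounded coordinates in some basis.

Then for \emph{every} $\gamma$-invariant valuation $w'$ on the $F$-vector space $M$ and every $k\ge0$,
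\[
w'(U^kx)\ge w'(x)-(d-1)q,\qquad w'((\gamma-1)^kx)\ge w'(x)+(k-d+1)q .
\]
\end{lem}

\begin{proof}
We have the Leibniz rule $U(fy)=\gamma(f)Uy+U(f)y$, with $w(Uf)\ge w(f)$. It shows that $x,Ux,\dots,U^{d-1}x$ is a basis. Write $U^dx=\sum_{l<d}c_lU^lx$. We claim that all $c_l$ lie in $\cO_F$.

Suppose instead that $\mu=\min_lw(c_l)/(d-l)$ is negative. Put
\[
w''\Bigl(\sum_{l<d} f_lU^lx\Bigr)=\min_l\,(w(f_l)+l\mu),
\]
and let $U_0$ be the $F$-linear map which agrees with $U$ on this basis. For $y\ne0$ we have $w''(U_0y)\ge w''(y)+\mu$, and the Leibniz rule gives $w''(Uy-U_0y)>w''(y)+\mu$. Hence $w''(U^kx-U_0^kx)>k\mu$.

By its Newton polygon, $Z^d-\sum c_lZ^l$ has a root $\lambda$ of valuation $\mu$ in a valued extension of $F$. The linear map $U^lx\mapsto\lambda^l$ ($l<d$) does not decrease valuations, and it sends $U_0^kx$ to $\lambda^k$. So $w''(U^kx)=w''(U_0^kx)=k\mu\to-\infty$. This contradicts boundedness and proves the claim.

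Thus $\Lambda=\bigoplus_{l<d}\cO_FU^lx$ is stable under $U$, and so is each $z^k\Lambda$. It follows that $U^kx\in\Lambda$ and $(\gamma-1)^kx\in z^k\Lambda$. Finally, $w'(Uy)\ge w'(y)-q$ by invariance, so $w'\ge w'(x)-(d-1)q$ on $\Lambda$.
\end{proof}

\subsection{The projector $\varphi\psi$}

In this subsection $r>s\ge pq$, and $F=\varphi(\cF_E^{s/p})$, which contains $z$. By Lemma \ref{lem:rings}(2),
\begin{equation}\label{eq:F}
w_r(\gamma f-f)\ge w_r(f)+p(q-p^c-1)\ge w_r(f)+q+1\qquad(f\in F).
\end{equation}
We apply Lemma \ref{lem:cyclic} over $F$ one factor at a time.

\begin{lem}\label{lem:rankone}
On $(1+X)^iF$, the operator $U-i$ increases $w_r$ by at least $1$. If $f=\sum_{i<p}(1+X)^if_i$ with $f_i\in F$, then $w_r(f_i)\ge w_r(f)-(p-1)q$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:F} and $\gamma(1+X)=(1+X)(1+z)$. It implies that $(1-U^{(p-1)p^N})f\to f_0$ as $N\to\infty$. Lemma \ref{lem:cyclic}, with $d\le p$, now bounds $f_0$. For the other $f_i$, multiply $f$ by $(1+X)^{-i}$.
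\end{proof}

\begin{defn}\label{def:small}
Fix $n\ge1$ and put $Q=pnq$. A \emph{$(\varphi,\gamma)$-module} is a free $\cF_E$-module $M$ of rank $n$ with commuting semilinear actions of $\varphi$ and $\gamma$, such that $\varphi(M)$ generates $M$.

A \emph{small model at $s$} is a $\gamma$-stable $\cF_E^s$-span $M^s$ of a basis of $M$ such that, for each $r>s$, some basis of $M^s$ satisfies
\[
w_r(\Mat(\gamma)-1)>pq .
\]
We call such a basis \emph{adapted to $r$}. For $s'\ge s$, $M^{s'}=\cF_E^{s'}M^s$ is a small model at $s'$.

We say $M$ is \emph{small} if it has a small model $M^{4Q}$ such that $\varphi(M^{4Q})$ generates $M^{4pQ}$. In that case $\psi(M^{ps})\subset M^s$ for $s\ge4Q$, by Lemma \ref{lem:rings}(3).
\end{defn}

\begin{prop}\label{prop:projector}
Let $D^\dagger(V)\otimes\cF\hookrightarrow M$ be an $\cF_E$-linear embedding compatible with $\varphi$ and $\gamma$, and let $M^s$ be a small model. Let $x\in D^\dagger(V)$ lie in both $M^s$ and $V\otimes\tR^s$. Then $\varphi\psi(x)\in V\otimes\tR^s$, and for all $r>s$ and $k\ge0$,
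\begin{align}
w_r((\gamma-1)^kx)&\ge w_r(x)+kq-Q,\label{eq:gamma}\\
w_r(\varphi\psi(x)-x)&\ge w_r((\gamma-1)x)-Q.\label{eq:psi}
\end{align}
In particular $w_{r/p}(\psi x)\ge(w_r(x)-Q)/p$.
\end{prop}

\begin{proof}
Fix $r>s$ and a basis $(e_l)$ adapted to $r$. Let $w^e$ be the valuation on $M^s$ for which $(e_l)$ is orthonormal over $\cF_E^s$. Let $w^0$ be the one for which $((1+X)^ie_l)_{i<p,\,l}$ is orthonormal over $F$. By Lemma \ref{lem:rankone},
\[
w^e-(p-1)q\le w^0\le w^e .
\]
We have $U(fe_l)=U(f)e_l+\gamma(f)Ue_l$ and $w^e(Ue_l)>(p-1)q$. Hence $U$ is the sum of the $F$-linear map $(1+X)^ie_l\mapsto i(1+X)^ie_l$ and an operator which increases $w^0$ by a fixed positive amount. So $U$ does not decrease $w^0$, and $U^p-U$ increases it by a fixed positive amount. It follows that
\[
x_N=U^{(p-1)p^N}x
\]
is a Cauchy sequence for $w^0$.

Let $M'$ be the $F$-span of the $U^kx$. On each factor it has dimension at most $pn$. It lies in $V\otimes\operatorname{Frac}\tR^s$, so it carries the $\gamma$-invariant valuation $w_r$ defined by $T$. Lemma \ref{lem:cyclic}, applied to $x$ and to $Ux$, gives \eqref{eq:gamma} and
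\[
w_r(x_N)\ge w_r(Ux)-(pn-1)q=w_r((\gamma-1)x)-Q .
\]
The coordinates of $x_N$ in a basis of each factor of $M'$ are Cauchy, so $(x_N)$ is Cauchy for $w_r$. This holds for every $r>s$. Moreover $x_N\in V\otimes\tR^s$, because $z$ is a unit. So $x_N$ converges in $V\otimes\tR^s$.

It remains to show that the limit is $x-\varphi\psi(x)$. This can be checked for one large $r$. Write $x=\sum_{i<p}(1+X)^i\varphi(y_i)$, and increase $s$ until $M^{s/p}$ is a small model and all $y_i$ lie in $M^{s/p}$ and in $V\otimes\tR^{s/p}$. Let $(e_l)$ be a basis of $M^{s/p}$ adapted to $r/p$. The $F$-span of $((1+X)^i\varphi(e_l))_l$ is stable under $U$, and $U-i$ is a strict contraction on it in this basis. So $U^{(p-1)p^N}$ tends to $0$ on the summand $i=0$, and to $1$ on the others.
\end{proof}

\section{Ramification bounds via small $(\varphi,\gamma)$-modules}\label{sec:ram}

\subsection{Small modules have small ramification}

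We use the following form of Fontaine's criterion (\cite[Proposition 1.5]{Fo85}; see also \cite{Yo10}). Let $F'/F$ be a finite Galois extension of local fields, and let $a\ge1$ be an integer. Suppose that $F'$ embeds in every finite extension $F''/F$ for which there is an $\cO_F$-algebra map $\cO_{F'}\to\cO_{F''}/\mathfrak m_F^a$. Then $\Gal(F'/F)^a=1$.

\begin{thm}\label{thm:small-ram}
Let $T$ be a lattice for $G_L$ such that $D^\dagger(V)\otimes\cF$ embeds in a small $(\varphi,\gamma)$-module $M$ of rank $n$. Put $k=c+8+\lceil\log_pn\rceil$. Then $G^{k+1}$ acts trivially on $\bar T=T/p$.
\end{thm}

\begin{proof}
The choice of $k$ gives $p^k\ge16pQ$.

\smallskip
\textbf{Bounded generators.} Let $(y_l)$ be finitely many generators of $D^\dagger(T)$ over $\bA_L^\dagger$. For $J$ large they lie in $M^{4p^JQ}$ and in $V\otimes\tR^{4p^JQ}$, and $w_{5p^JQ}(y_l)$ is bounded below independently of $J$. Write
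\[
y_l=\sum_{0\le i<p^J}(1+X)^i\varphi^J(x_{il}),\qquad x_{il}=\psi^J((1+X)^{-i}y_l)\in D^\dagger(T).
\]
Apply Proposition \ref{prop:projector} $J$ times. We find that $x_{il}$ lies in $M^{4Q}$ and in $V\otimes\tR^{4Q}$, and that for $J$ large
\[
w_{5Q}(x_{il})\ge p^{-J}w_{5p^JQ}(y_l)-Q/(p-1)\ge-2Q .
\]
By \eqref{eq:reduce} and \eqref{eq:gamma}, for all $a\ge0$,
\begin{equation}\label{eq:gens}
v(\bar x_{il})\ge-7Q,\qquad v((\gamma-1)^a\bar x_{il})\ge aq-8Q .
\end{equation}
Each $t$ in the finite set $\bar T$ can be written as $\sum\alpha_l\bar y_l$, with $\alpha_l\in\Cf$ independent of $J$. As $t$ is fixed by $\varphi$, we also have $t=\sum\alpha_l^{1/p^J}\varepsilon^{i/p^J}\bar x_{il}$. So for $J$ large,
\begin{equation}\label{eq:span}
\bar X\,\bar T\subset\sum_{i,l}\cO_{\Cf}\,\bar x_{il}.
\end{equation}

\textbf{The action of $G^k\cap H$.} Let $\bE'/\bE_L$ be the splitting field of $\bar T$. Let $\Omega$ be the matrix, in an $\Fp$-basis of $\bar T$, of a basis of $(\bar T\otimes\cO_{\bE'})^{H_L}$. Its entries generate $\bE'$ over $\bE_L$, and $\varphi(\Omega)=\Omega A$ for a matrix $A$ over $\cO_{\bE_L}$. By \eqref{eq:gens} and \eqref{eq:span}, $\bar X^{8Q}\Omega^{-1}$ is integral.

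Consider a finite extension $\bE''/\bE_L$ and an $\cO_{\bE_L}$-algebra map $\cO_{\bE'}\to\cO_{\bE''}/\bar X^{8pQ+1}$. Lift the image of $\Omega$ to a matrix $\Omega'$ over $\cO_{\bE''}$. Then $\bar X^{8Q}\Omega'^{-1}$ is integral, so $R=\Omega'A\,\varphi(\Omega')^{-1}$ is $1$ modulo $\bar X$. The convergent product
\[
\Omega''=\cdots\varphi^2(R)^{-1}\varphi(R)^{-1}R^{-1}\,\Omega'
\]
satisfies $\varphi(\Omega'')=\Omega''A$. Thus $\Omega''\Omega^{-1}$ has entries in $\Fp$, and $\bE'\subset\bE''$.

By Fontaine's criterion, $H_L^{e(8pQ+1)}$ acts trivially on $\bar T$, where $e=e(\bE_L/\bE)$. By \eqref{eq:herbrand}, $G^k\cap H=H_L^u$ with $u\ge e(p^k-p^c)\ge e(8pQ+1)$. So $G^k\cap H$ acts trivially.

\smallskip
\textbf{The cyclotomic direction.} By compactness, $\bE'\subset\bE_{L'}$ for some finite $L'/L$ with $G^k\subset G_{L'}$. Put $a=p^{k+1}/q$, and choose $g\in G^{k+1}$ with $\chi(g)=\chi(\gamma)^a$. The group $G^{k+1}$ is topologically generated by $g$ and $G^{k+1}\cap H$, so it suffices to treat $g$.

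On $\bar x_{il}\in\bar T\otimes\bE'$, the operator $g\otimes g-1$ acts as $\gamma^a-1=(\gamma-1)^a$. By \eqref{eq:gens} and Lemma \ref{lem:norms},
\[
v((g\otimes g-1)\bar x_{il})\ge p^{k+1}-8Q,\qquad v((1\otimes g-1)\bar x_{il})\ge p^{k+1}-p^k-1-7Q .
\]
Both numbers exceed $1$, so $v((g\otimes1-1)\bar x_{il})>1$. By \eqref{eq:span}, $v(gt-t)>0$ for all $t\in\bar T$. This means $gt=t$.
\end{proof}

\subsection{Two sources of small modules}\label{ss:small}

Put $t=\log(1+X)$ and $\ell=\log X$. If $V$ is a semistable representation of $G_L$, then by \cite[Th\'eor\`eme 3.6, Proposition 3.7]{Be02},
\begin{equation}\label{eq:berger}
D^\dagger(V)\otimes\cR[\ell,1/t]=D_{\mathrm{st}}(V)\otimes_{L_0}\cR[\ell,1/t],
\end{equation}
compatibly with $\varphi$, the Galois action and the monodromy operator $N$. Here $N$ acts on $\cR[\ell]$ as $-\kappa^{-1}d/d\ell$, for a constant $\kappa\in\mathbb Q^\times$.

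\begin{prop}\label{prop:st}
If $V$ is semistable of dimension $n$ over $E$, then $D^\dagger(V)\otimes\cF$ is small.
\end{prop}

\begin{proof}
Take the kernel of $N$ in \eqref{eq:berger}. A basis $(d_l)$ of $D_{\mathrm{st}}(V)$ over $L_0\otimes E$ gives the basis $\exp(\kappa\ell N)d_l$ of $D^\dagger(V)\otimes\cF$. If $\Phi$ is the matrix of $\varphi$ on $(d_l)$, then
\[
\Mat(\gamma)=\exp\Bigl(\kappa N\log\frac{\gamma X}{X}\Bigr),\qquad
\Mat(\varphi)=\exp\Bigl(\frac{\kappa N}{p}\log\frac{\varphi X}{X^p}\Bigr)\Phi .
\]
Both logarithms converge in $\cR^q$, so both matrices lie in $\GL_n(\cR_E^q)$. The $\cF_E^{4Q}$-span of this basis does not depend on $(d_l)$. Since $N$ is nilpotent, we can choose $(d_l)$ so that the matrix of $N$ is as small as we like. This gives a basis adapted to any given $r$.
\end{proof}

The next statement is an explicit form of the uniform overconvergence proved in \cite{BC08} by the Tate--Sen method.

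\begin{prop}\label{prop:trivial}
If $T$ has rank $n$ and $G_L$ acts trivially on $T/p$, then $D^\dagger(V)\otimes\cF$ is small.
\end{prop}

\begin{proof}
Let $(t_l)$ be an $\cO_E$-basis of $T$. For $s\ge4Q$, consider the statement
\begin{itemize}
\item[$(*)_s$] $D^\dagger(T)$ has a basis $(e_l)$ in $V\otimes\tR^s$ such that $e_l\equiv t_l\bmod p$ and $w_r(e_l-t_l)\ge r-s/4-Q$ for all $r>s$.
\end{itemize}
Any lifts of the $\bar t_l$ to $D^\dagger(T)$ form a basis, and they satisfy $(*)_s$ for $s$ large, by \eqref{eq:mono} applied to $(e_l-t_l)/p$.

Assume $(*)_s$. As $r-s/4-Q>2Q$, the $e_l$ form a basis of $V\otimes\tR^s$ which is orthonormal for each $w_r$. By Lemma \ref{lem:rings}(1), $\Mat(\gamma)\in\GL_n(\cR_E^s)$ and $\Mat(\varphi)\in\GL_n(\cR_E^{ps})$. Since $(\gamma-1)t_l\in pT$,
\[
w_r((\gamma-1)e_l)\ge r-s/4-Q>pq .
\]
So the $e_l$ span a small model at $s$, and it suffices to prove $(*)_{4Q}$.

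If $s\ge4pQ$, then \eqref{eq:psi} gives
\[
w_{r/p}(\psi(e_l)-t_l)\ge(r-s/4-2Q)/p\ge r/p-s/(4p)-Q .
\]
Also $\psi(e_l)\equiv t_l\bmod p$. So $(*)_s$ implies $(*)_{s/p}$, and we conclude by descending from $s=4p^JQ$.
\end{proof}

\subsection{The conductor of a de Rham lattice}

\begin{thm}\label{thm:conductor}
Let $T$ be a de Rham lattice of rank $n$ for $G_K$, and let $m\ge1$. Then
\[
\cond(T)-\log_pn-13\le b(T/p^m)\le\cond(T)+m+\log_pn+13 .
\]
\end{thm}

\begin{proof}
\textbf{The upper bound.} Let $L/K$ be a finite extension over which $T$ is semistable. Passing to the Galois closure over $\Qp$ does not change $b(L)$. Take $c=\lfloor b(L)\rfloor+1$. Proposition \ref{prop:st} and Theorem \ref{thm:small-ram} give $b(T/p)\le b(L)+\log_pn+11$. Now apply Lemma \ref{lem:sen}.

\textbf{The lower bound.} Let $L$ be the Galois closure over $\Qp$ of the splitting field of $T/p$, so $b(L)=b(T/p)$. Again take $c=\lfloor b(L)\rfloor+1$. By Proposition \ref{prop:trivial}, $M=D^\dagger(V)\otimes\cF$ is small. Choose a finite Galois extension $L_1/L$ over which $V$ is semistable, and put $D=D_{\mathrm{st}}(V|_{G_{L_1}})$.

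Let $D'$ be a summand in the slope decomposition of $D^{N=0}$. After enlarging $E$, there is $\alpha\in E^\times$ such that $(D',\alpha^{-1}\varphi)$ has slope $0$. With its action of $\Gal(L_1/L)$, it is then the crystalline module of a potentially unramified representation $V'$ of $G_L$. The inertia group acts on $V'$ and on $D'$ with the same kernel.

Apply \eqref{eq:berger} over $L_1$ to $V'$ and to $V$, and take the kernel of $N$ and the $H_L$-invariants. This embeds $D^\dagger(V')\otimes\cF$ in $(M,\alpha^{-1}\varphi)$, which is still small. For a stable lattice $T'\subset V'$, Theorem \ref{thm:small-ram} and Lemma \ref{lem:sen} show that $G^u$ acts trivially on $T'/p^2$ whenever $u>b(L)+\log_pn+13$. A matrix of finite order which is $1$ modulo $p^2$ equals $1$. So $G^u$ acts trivially on each $D'$, hence on $D^{N=0}$.

Inertia acts on $D$ through a finite group and commutes with $N$, and each $\ker N^{i+1}/\ker N^i$ embeds in $\ker N$. So $G^u$ acts trivially on $D$. We get $\cond(T)\le b(T/p)+\log_pn+13$, and $b(T/p)\le b(T/p^m)$.
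\end{proof}

\section{The machinery for lifting modulo $p^\epsilon$}\label{sec:machine}

\subsection{Integral structures of bounded height}

Fix an integer $k\ge1$ with $G^k\subset G_K$. Write $D(-)$ for the \'etale $(\varphi,\Gamma)$-module of a mod $p$ representation of $G_K$, and $\varpi$ for a uniformizer of $E$.

\begin{lem}\label{lem:flatten}
Put $\epsilon_0=(1+np^k[K:\Qp])^{-1}$. Let $\bar T$ be a free $\cO_E/p$-module of rank $n$ with a continuous action of $G_K/G^k$. Then there is an integer $e'$ with $\epsilon_0\le v_p(\varpi^{e'})\le1$ such that $D(\bar T/\varpi^{e'})=\fM[1/\bar X]$, where:
\begin{enumerate}
\item $\fM$ is free of rank $n$ over $(\cO_E/\varpi^{e'})\otimes_{\Fp}\cO_{\bE_K}$, and stable under $\varphi$ and $\Gamma$;
\item the submodule generated by $\varphi(\fM)$ contains $\bar X^{p^{k+1}}\fM$;
\item for integers $k'\ge k$, the group $G^{k'}$ acts trivially on $\fM/\bar X^{p^{k'}-p^k}$.
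\end{enumerate}
\end{lem}

\begin{proof}
Let $K'/K$ be the splitting field of $\bar T$, and put $\cO'=\cO_{\bE_{K'}}$. Let $e$ be the ramification index of $E$. For $0\le i\le e$, put $\fN_i=(\bar T[\varpi^i]\otimes\cO')^{H_K}$.

Let $(y_l)$ be a basis of $\cO'$ over $\cO_{\bE_K}$, with trace dual basis $(y_l^*)$. By Lemma \ref{lem:norms}(1), $v(y_l^*)\ge-p^k$. Every $x\in\bar T$ equals $\sum_ly_l^*\sum_ggx\otimes gy_l$, where $g$ runs over $\Gal(\bE_{K'}/\bE_K)$. Hence
\begin{equation}\label{eq:sandwich}
\bar X^{p^k}\,\bar T[\varpi^i]\otimes\cO'\ \subset\ \fN_i\otimes\cO'\ \subset\ \bar T[\varpi^i]\otimes\cO'.
\end{equation}
Applying $\varphi$ shows that $\fN_i$ satisfies (2). It satisfies (3) by Lemma \ref{lem:norms}(2). Both properties pass to quotients.

To obtain freeness, put $\fL_i=\varpi^i\fN_{i+1}\cong\fN_{i+1}/\fN_i$. By \eqref{eq:sandwich},
\[
\fN_1=\fL_0\supset\fL_1\supset\dots\supset\fL_{e-1}\supset\bar X^{p^k}\fN_1 .
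\]
The quotient $\fN_1/\bar X^{p^k}\fN_1$ has dimension at most $np^k[K:\Qp]$ over $\cO_E/\varpi$. So $\fL_a=\dots=\fL_{a+e'-1}$ for some $a$ and some $e'\ge\epsilon_0e$. Take $\fM=\fN_{a+e'}/\fN_a$. Multiplication by $\varpi$ identifies its consecutive graded pieces, and these are free of rank $n$ over $(\cO_E/\varpi)\otimes\cO_{\bE_K}$. A basis of the top piece therefore lifts to a basis of $\fM$.
\end{proof}

\subsection{Approximate points of flat formal schemes}

Let $\cO\subset\bZp$ be the ring of integers of the Galois closure of $K$. We need a standard inequality of \L{}ojasiewicz type.

\begin{lem}\label{lem:loj}
Let $S$ be a flat $\cO$-algebra, topologically of finite type. There is an integer $d$ such that, for all $a>0$, every $\cO$-algebra map $\phi:S\to\bZp/p^a$ agrees modulo $p^{a/d}$ with an $\cO$-algebra map $S\to\bZp$.
\end{lem}

\begin{proof}
A fixed product of minimal primes of $S$ is zero. So $\phi$ kills one of them modulo a fixed fractional power of $p^a$, and we may assume $S$ is a domain.

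By Noether normalization, $S$ is finite over a subring $S_0=\cO\langle x_1,\dots,x_r\rangle$, of generic degree $d$, say. Let $(f_i)$ generate $S$ as an $S_0$-module. Let $S'$ be the integral closure of $S_0$ in a normal closure of $\operatorname{Frac}S$, and let $\sigma$ run over the $d$ embeddings $S\to S'$ over $S_0$. Lift $\phi|_{S_0}$ to a map $S_0\to\bZp$, and extend it to $\phi':S'\to\bZp$.

Since $S_0$ is normal, the polynomial $\prod_\sigma(Z-\sum_iC_i\,\sigma f_i)$ lies in $S_0[Z,(C_i)]$. It vanishes at $Z=\sum C_if_i$. Applying $\phi$ gives
\[
\prod_\sigma\sum_iC_i\bigl(\phi(f_i)-\phi'\sigma(f_i)\bigr)\equiv0\pmod{p^a}.
\]
By Gauss's lemma one factor vanishes modulo $p^{a/d}$. The corresponding $\phi'\sigma$ is the required map.
\end{proof}

\subsection{A uniform lifting theorem}

Let $\cX$ be the Emerton--Gee stack of rank $n$ projective \'etale $(\varphi,\Gamma)$-modules for $K$, over $\cO$. We use three results of \cite{EG23}.
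\begin{itemize}
\item[{[1]}] $\cX$ is limit preserving. For finite $A$, its $A$-points are the representations of $G_K$ of rank $n$ over $A$ (\S1.2, \S3.2).
\item[{[2]}] For each Hodge type $\lambda$ there is a closed substack $\cX^\lambda$ whose $\cO_E$-points are the crystalline lattices of type $\lambda$. It is a $p$-adic formal algebraic stack, flat and of finite type over $\cO$ (Theorem 4.8.12).
\item[{[3]}] There is a finite set $\mathcal W$ of regular Hodge types such that the $\cX^\lambda$, $\lambda\in\mathcal W$, contain all $\bFp$-points of $\cX$.
\end{itemize}
To see [3], recall that every $\bFp$-point lies on some $\cX^\lambda$ with $\lambda$ regular (Theorem 1.2.2). Each such $\cX^\lambda$ is supported on a union of the finitely many irreducible components of $\cX_{\mathrm{red}}$ (Theorems 1.2.1 and 4.8.14).

\begin{thm}\label{thm:eps}
There is $\epsilon=\epsilon(K,n,k)>0$ such that every continuous $\bar\rho:G_K/G^k\to\GL_n(\bZp/p)$ agrees modulo $p^\epsilon$ with a crystalline representation $G_K\to\GL_n(\bZp)$ of Hodge type in $\mathcal W$.
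\end{thm}

\begin{proof}
Each $\bar\rho$ is defined over some $\cO_E/p$. Take the module $\fM$ of Lemma \ref{lem:flatten}, extend its coefficients to $\bZp/p^{\epsilon_0}$, and choose a basis. Let $B$ be the product of one copy of $\bZp/p^{\epsilon_0}$ for each $\bar\rho$.

Forming power series commutes with products. So the matrices of $\varphi$ and $\Gamma$ assemble to matrices over the power series ring $B\,\widehat\otimes\,\cO_{\bE_K}$. By Lemma \ref{lem:flatten}(2), the matrix of $\varphi$ becomes invertible after inverting $\bar X$. By Lemma \ref{lem:flatten}(3), the action of $\Gamma$ is continuous. We obtain a point of $\cX(B)$, which by [1] comes from a finitely generated $\cO$-subalgebra $B_0\subset B$. Thus every $\bar\rho\bmod p^{\epsilon_0}$ is induced by a map $f:B_0\to\bZp/p^{\epsilon_0}$.

Let $I_\lambda\subset B_0$ be the ideal cutting out $\cX^\lambda$. By [3], $(\prod_{\lambda\in\mathcal W}I_\lambda)^{d_0}=0$ for some $d_0$. Put $\epsilon_1=\epsilon_0/(d_0\#\mathcal W)$. For each $f$, some $f(I_\lambda)$ vanishes modulo $p^{\epsilon_1}$. So $\bar\rho\bmod p^{\epsilon_1}$ is a point of $\cX^\lambda$.

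Using [2], fix smooth surjections $\operatorname{Spf}S_\lambda\to\cX^\lambda$, with $S_\lambda$ flat and topologically of finite type. The ring $\bZp/p^{\epsilon_1}$ is strictly henselian, so our point lifts to a map $S_\lambda\to\bZp/p^{\epsilon_1}$. Lemma \ref{lem:loj}, applied to the finitely many $S_\lambda$, gives a uniform $\epsilon$ and a crystalline lattice whose $(\varphi,\Gamma)$-module is isomorphic to that of $\bar\rho$ over $\bZp/p^\epsilon$. By [1], this isomorphism is defined over a finite subring, and comes from an isomorphism of Galois representations.
\end{proof}

\section{The existence of crystalline lifts of bounded weight}\label{sec:main}

\subsection{Lifting extensions}

\begin{defn}
A finite $\cO_E[G_K]$-module is \emph{$N$-crystalline} if, after enlarging $E$, it is a quotient of a crystalline lattice of rank at most $N$ with Hodge--Tate weights in $[-N,N]$.
\end{defn}

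This property passes to subquotients. It passes to extensions up to an arbitrarily small power of $p$.

\begin{lem}\label{lem:ext}
Given $N$, $m$ and a rational number $\eta>0$, there is $N'$, independent of $E$, with the following property. If $0\to M'\to M\to M''\to0$ is exact, $p^mM=0$, and $M'$ and $M''$ are $N$-crystalline, then $p^\eta M$ is $N'$-crystalline.
\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $K$, $N$, $m$ and $\eta$. We normalize lengths so that $\cO_E/p$ has length $1$.

Choose crystalline lattices $\Lambda'\twoheadrightarrow M'$ and $\Lambda''\twoheadrightarrow M''$. Put $W=\Hom(\Lambda'',\Lambda')$, and let $W_1$ be the kernel of $W\to\Hom(\Lambda'',M')$. We may twist $\Lambda'$ by $\chi^a$ for any $a\in(p-1)p^m\mathbb Z$. Fix $N^2+1$ such $a$, all large enough to make the weights of $W$ at most $-2$. Fix also $g$ in the inertia group $I_K$ with $\chi(g)$ of infinite order.

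Let $\delta$ be the least distance between the numbers $\chi(g)^{-a}$. The element $g$ has at most $N^2$ eigenvalues on $W(-1)$, and each is at distance less than $\delta$ from at most one of these numbers. So after one of these twists, $\det(g-1\mid W(-1))$ has bounded valuation. The module of coinvariants $C=W_1(-1)_{I_K}$ then has length at most a bounded integer $\mu\ge1$.

Let $K_d/K$ be the unramified extension of degree $d$. Let $\sigma$ be Frobenius, and put $\nu_d=1+\sigma+\dots+\sigma^{d-1}$. By Tate duality, $H^2(K_d,W_1)=C/(\sigma^d-1)C$, and the image of restriction from $H^2(K,W_1)$ is
\[
C_d=\nu_dC/(\sigma^d-1)C .
\]
Since $p^\mu C=0$, we have $\nu_{p^\mu d}C\subset(\sigma^d-1)C$. So the lengths of the $C_d$ for $d=1,p^\mu,p^{2\mu},\dots$ have sum at most $\mu$. Hence some bounded $d$ has $p^\eta C_d=0$.

Pull $M$ back to $\Lambda''$. This gives a class $\xi\in H^1(K,\Hom(\Lambda'',M'))$. The obstruction to lifting $p^\eta\xi|_{K_d}$ to $H^1(K_d,W)$ lies in $p^\eta C_d=0$. A lift defines an extension $\Lambda$ of $\Lambda''$ by $\Lambda'$ over $K_d$. It is crystalline: the weights of $W$ are at most $-2$, so $H^1_f(K_d,W[1/p])=H^1(K_d,W[1/p])$ by \cite[Corollary 3.8.4]{BK90} and the Euler characteristic formula.

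By construction there is a $G_{K_d}$-map $\Lambda\to M$ whose image is the preimage of $p^\eta M''$. This image contains $p^\eta M$. So $p^\eta M$ is a subquotient of a finite quotient of $\operatorname{Ind}_{G_{K_d}}^{G_K}\Lambda$. The induced lattice is crystalline, of bounded rank and bounded weights.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a set of lattices of rank $n$ for $G_K$. The following are equivalent:
\begin{enumerate}
\item[(i)] $b(T/p)$ is bounded on $\Sigma$;
\item[(ii)] for some $\epsilon>0$, every $T/p^\epsilon$ has a crystalline lift of rank $n$;
\item[(ii$'$)] for some $\epsilon>0$, every $T/p^\epsilon$ has a crystalline lift of rank $n$ and Hodge type in $\mathcal W$;
\item[(iii)] for each $m$ there are $N$ and $h$ such that every $T/p^m$ is a quotient of a crystalline lattice of rank at most $N$ with weights in $[0,h]$.
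\end{enumerate}
If $\Sigma$ consists of de Rham lattices, these conditions hold if and only if $\cond(T)$ is bounded on $\Sigma$. In particular, they hold for the set of all semistable lattices of rank $n$.
\end{thm}

\begin{proof}
Theorem \ref{thm:eps} shows that (i) implies (ii$'$), and (ii$'$) implies (ii).

Assume (ii), with $\epsilon=2^{-r}$. By Theorem \ref{thm:conductor}, $b(T/p^\epsilon)\le b(K)+\log_pn+14$. By Lemma \ref{lem:sen}, $b(T/p)\le b(T/p^\epsilon)+2r$. This gives (i). Theorem \ref{thm:conductor}, applied in rank at most $N$, also shows that (iii) implies (i).

Assume (ii$'$). Call a rational number $a>0$ good if there is an $N$ such that all the $T/p^a$ are $N$-crystalline. Then $\epsilon$ is good. If $a$ is good, apply Lemma \ref{lem:ext} with $\eta=a/2$ to
\[
0\to T/p^a\to T/p^{2a}\to T/p^a\to0 .
\]
Since $p^{a/2}(T/p^{2a})\cong T/p^{3a/2}$, the number $3a/2$ is good. So every $m$ is good. Twisting by a power of $\chi^{(p-1)p^m}$ moves the weights into an interval $[0,h]$, which gives (iii).

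The statement about conductors follows from the two inequalities of Theorem \ref{thm:conductor}.
\end{proof}

\end{document}
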